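\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\diver}{\operatorname{div}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\begin{document}

\title[Navier--Stokes--Fourier system with thermal noise]{Global well-posedness for the
two-dimensional Navier--Stokes--Fourier system with thermal noise}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The incompressible Navier--Stokes--Fourier system with spatially correlated
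Landau--Lifshitz noise is shown to be globally well posed on the two-dimensional torus.
The initial velocity and the square root of the initial temperature may be arbitrarily
large in $H^s$, $s>0$, the temperature may vanish, and the noise intensity is arbitrary.
The solution conserves energy, satisfies the temperature equation without a defect
measure, and is unique among all weak solutions obeying the energy inequality. Data of
merely finite energy admit martingale solutions that are regular for positive times,
and there is an invariant measure at every energy. Because the noise converts heat
into kinetic energy, the dissipation estimate of the classical planar theory is not
available. It is replaced by a monotonicity formula for the energy at high frequencies,
which rests on the Korn--Sobolev inequality in $L^1$.
\end{abstract}

\keywords{Fluctuating hydrodynamics, Navier--Stokes--Fourier system, gradient noise,
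global regularity, monotonicity formula, pathwise uniqueness.}

\subjclass[2020]{60H15, 35R60, 35Q35, 76D03}

\maketitle

\section{Introduction}

On mesoscopic scales, a viscous heat-conducting fluid is subject to a random stress
and a random heat flux \cite[Chapter IX]{LiPi80}. Their amplitudes are fixed by the
fluctuation--dissipation relation and depend on the temperature \cite{Ott05}.
Gess, Sauerbrey, and Wu \cite{GSW26} recently constructed global weak solutions and
local strong solutions to the resulting incompressible system in three dimensions.
We address the question whether the system is globally well posed in two dimensions,
as the Navier--Stokes equations are, and we answer it affirmatively for every noise
intensity.

The equations for the velocity $u$ and the temperature $\theta\ge0$ on
$\T^2=\R^2/{\mathbb Z}^2$ read
\begin{equation}\label{1.eq}
\begin{aligned}
  du+\Pi(u\cdot\na u)\,dt &= \diver(Du)\,dt-\Pi\diver(\sqrt\theta\circ dB),
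  \qquad \diver u=0,\\
  d\theta+u\cdot\na\theta\,dt &= (\Delta\theta+|Du|^2)\,dt
  -\sqrt\theta\,Du:\circ\,dB-\diver(\theta\circ dW).
\end{aligned}
\end{equation}
Here $Du=\frac12(\na u+\na u^T)$, $\Pi$ is the Helmholtz projection, and $\circ$
denotes Stratonovich integration. The independent Wiener processes $B$ and $W$ take
values in symmetric matrix fields and vector fields, respectively. They are specified
in section \ref{sec.frame}.

\subsection{Energy structure}

Formally, \eqref{1.eq} conserves the total energy $\int(\frac12|u|^2+\theta)dx$.
Following \cite{GSW26}, we use the variables
$$
  Z=(u,\psi),\qquad \psi=\sqrt{2\theta},
$$
in which the energy is quadratic and equals $\frac12\|Z\|^2$. Throughout, $\|\cdot\|$
and $\langle\cdot,\cdot\rangle$ are the norm and inner product of $L^2(\T^2)$. Set
$$
  \D Z=(Du,\na\psi),\qquad AZ=(\tfrac12\Delta u,\Delta\psi).
$$
Up to the pressure gradient, \eqref{1.eq} becomes
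\begin{equation}\label{1.Z}
  dZ+u\cdot\na Z\,dt=AZ\,dt+\Big(0,\frac{|\D Z|^2}{\psi}\Big)dt
  +\sum_k\Sigma_kZ\circ d\beta_k,
\end{equation}
with real Brownian motions $\beta_k$ and skew-symmetric first-order operators
$\Sigma_k$ that couple $u$ and $\psi$.

The classical planar theory starts from a bound for $\int_0^T\|\na u\|^2dt$.
For \eqref{1.Z}, the energy balance contains no dissipation. The kinetic energy alone
formally satisfies
$$
  \frac{d}{dt}\E\|u\|^2+\Big(1+\frac{F_1}2\Big)\E\|\na u\|^2
  =\frac{F_1}2\E\|\na\psi\|^2+\frac{F_2}2\E\|\psi\|^2,
$$
where $F_1$ and $F_2$ are the noise constants in \eqref{1.noise}, and the energy does
not control the right-hand side. Integration of the equation for $\psi$ gives a bound
for $\int_0^T\!\int|\D Z|^2/\psi\,dxdt$ \cite{GSW26}. Under the scaling
$Z\mapsto\lambda Z(\lambda^2t,\lambda x)$, however, this bound is supercritical, while
the energy and the gradient noise are critical. One therefore has to exclude that a
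fixed amount of energy is passed to ever smaller scales.

\subsection{State of the art}

Global well-posedness of the planar Navier--Stokes equations is classical
\cite{Lad59}. It persists under multiplicative noise, including gradient noise that
satisfies a parabolicity condition; see \cite{AgVe24,FlGa95,MiRo05} and the references
there. In these works the noise coefficients depend on the velocity, not on a
temperature, and the kinetic energy inequality controls $\na u$ in $L^2$. The same is
true for correlated thermal noise at a prescribed constant temperature \cite{GHW23}.

For the deterministic incompressible Navier--Stokes--Fourier system we refer to
\cite{BFM09}. When the coefficients are constant, the velocity equation can be solved
first, and the temperature then solves a linear equation. Thermal noise destroys this
triangular structure. Martingale solutions for heat-conducting compressible fluids
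driven by a random body force were constructed in \cite{BrFe20}. For scalar equations
with conservative square-root noise, there is a well-posedness theory based on a
kinetic formulation \cite{FeGe24}.

The closest work is \cite{GSW26}. It introduces the variable $\psi$ and proves three
results on $\T^3$. First, there are global weak martingale solutions, in which
$|\D Z|^2/\psi$ is replaced by a possibly larger measure and energy conservation by an
inequality. Second, regular data give rise to local strong solutions with positive
temperature. Third, a weak solution agrees with a strong solution of class $C^1$ in
space as long as the latter exists. To our knowledge, neither global regularity nor
global uniqueness was known for \eqref{1.eq} with large data in two dimensions.

\subsection{Stochastic framework and main results}\label{sec.frame}

Let $f_n,g_n\in C^2(\T^2)$, $n\in\N$, satisfy
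$\sum_n(\|f_n\|_{C^2}^2+\|g_n\|_{C^2}^2)<\infty$, and assume that
\begin{equation}\label{1.noise}
  F_1=\sum_nf_n^2,\quad F_2=\sum_n|\na f_n|^2,\quad
  G_1=\sum_ng_n^2,\quad G_2=\sum_n|\na g_n|^2
\end{equation}
do not depend on $x$. These assumptions are in force throughout the paper. Let
$$
  S_1=\sqrt2\,e_1\otimes e_1,\qquad S_2=\sqrt2\,e_2\otimes e_2,\qquad
  S_3=e_1\otimes e_2+e_2\otimes e_1,
$$
and let $(\sigma_k,b_k)_{k\in\N}$ enumerate the pairs $(f_nS_i/\sqrt2,0)$, $i=1,2,3$,
and $(0,g_ne_i)$, $i=1,2$. A \emph{stochastic basis} is a filtered probability space
satisfying the usual conditions, together with independent Brownian motions
$\beta=(\beta_k)$ relative to its filtration. The noise in \eqref{1.eq} is
$B=\sqrt2\sum_k\sigma_k\beta_k$ and $W=\sum_kb_k\beta_k$.

We work in the Hilbert space $H$ and the closed convex cone $K$ given by
$$
  H=\{(u,\psi)\in L^2(\T^2;\R^2\times\R):\diver u=0\},\qquad
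  K=\{(u,\psi)\in H:\psi\ge0\}.
$$
The noise operators in \eqref{1.Z} are
$$
  \Sigma_kZ=(\Sigma_k^uZ,\Sigma_k^\psi Z)
  =\Big(-\Pi\diver(\psi\sigma_k),\
  -\sigma_k:\na u-b_k\cdot\na\psi-\tfrac12\psi\diver b_k\Big).
$$
By Lemma \ref{lem.noise} below, the It\^o correction $\frac12\sum_k\Sigma_k^2$ equals
$$
  LZ=(\nu_1\Delta u,\ \nu_2\Delta\psi-\nu_0\psi),\qquad
  \nu_0=\frac{F_2}4+\frac{G_2}8,\quad \nu_1=\frac{F_1}4,\quad
  \nu_2=\frac{F_1}4+\frac{G_1}2.
$$
Where $\psi=0$, the quotient $|\D Z|^2/\psi$ is defined as $0$ if $\D Z=0$ and as
$\infty$ otherwise.

\begin{definition}\label{def.weak}
Let $Z_0\in K$ and let a stochastic basis be given. A \emph{weak solution} with
initial datum $Z_0$ is an adapted $K$-valued process $Z$ with weakly right-continuous
paths for which there is an adapted, locally finite random measure $q$ on
$[0,\infty)\times\T^2$ such that, almost surely:
\begin{enumerate}
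\item $\|Z(t)\|\le\|Z_0\|$ for all $t\ge0$;
\item $Z(t)\in W^{1,1}(\T^2)$ for a.e.\ $t$, and $q\ge(|\D Z|^2/\psi)\,dxdt$;
\item for all $t\ge0$ and all trigonometric polynomials $\Phi=(v,\varphi)\in H$,
$$
  \mathcal R_\Phi[Z](t)=\int_{[0,t]\times\T^2}\varphi\,dq,
$$
where
$$
  \mathcal R_\Phi[Z](t):=\langle Z(t)-Z_0,\Phi\rangle
  -\int_0^t\langle Z,(A+L)\Phi+u\cdot\na\Phi\rangle dr
  +\sum_k\int_0^t\langle Z,\Sigma_k\Phi\rangle d\beta_k.
$$
\end{enumerate}
\end{definition}

This is the planar version of the globally admissible weak solutions of \cite{GSW26},
written for their right-continuous representatives. The It\^o form of the temperature
equation in \eqref{1.eq} is
\begin{equation}\label{1.theta}
\begin{aligned}
  d\theta+u\cdot\na\theta\,dt
  &=\Big((1+\nu_2)\Delta\theta+\Big(1+\frac{F_1}2\Big)|Du|^2
  -\frac{F_1}2|\na\sqrt\theta|^2-\frac{F_2}2\theta\Big)dt\\
  &\quad-\sum_k\big(\sqrt{2\theta}\,\sigma_k:\na u+\diver(\theta b_k)\big)d\beta_k.
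\end{aligned}
\end{equation}

\begin{theorem}[Global well-posedness]\label{thm.main}
Let $Z_0\in K$.

{\rm (a)} On some stochastic basis there is a weak solution with initial datum $Z_0$
that has, almost surely, the following properties:
\begin{enumerate}
\item[(i)] $Z\in C([0,\infty);H)$ and $\|Z(t)\|=\|Z_0\|$ for all $t\ge0$.
\item[(ii)] For all $T>0$,
\begin{equation}\label{1.X}
  X_{\alpha,T}(Z):=\sup_{0<t\le T}t^\alpha\|\na Z(t)\|^2
  +\int_0^Tt^\alpha\|\Delta Z\|^2dt<\infty
\end{equation}
holds with $\alpha=2$, and also with $\alpha=1-s$ if $Z_0\in H^s(\T^2)$, $0<s\le1$.
\item[(iii)] The temperature $\theta=\psi^2/2$ satisfies \eqref{1.theta}, tested with
smooth functions of $x$, on every compact subinterval of $(0,\infty)$.
\end{enumerate}

{\rm (b)} Let in addition $Z_0\in H^s(\T^2)$ for some $s>0$. Then on every stochastic
basis there is exactly one weak solution $Z$ with initial datum $Z_0$. It is adapted to
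the augmented filtration of $\beta$ and satisfies {\rm (i)--(iii)}. If $Z^j$ are weak
solutions on the same basis whose initial data converge to $Z_0$ in $H$, then
$Z^j\to Z$ in $H$, locally uniformly in time, in probability.
\end{theorem}

\begin{corollary}[Invariant measures]\label{coro.inv}
For every $E_0>0$, the solutions define a Feller Markov semigroup on
$$
  \mathcal X=\Big\{Z\in K\cap H^1(\T^2):\ \|Z\|^2=E_0,\ \int_{\T^2}u\,dx=0\Big\},
$$
endowed with the metric of $H$. This semigroup has an invariant probability measure.
\end{corollary}

\begin{remark}[Discussion of the assumptions]\rm
(i) The conditions on the noise are those of \cite{GSW26}, with one more derivative.
They hold for space-time white noise convolved with a smooth kernel. None of the
constants in \eqref{1.noise} has to be small.

(ii) The condition $Z_0\in K$ means that $u_0\in L^2$ is solenoidal and
$0\le\theta_0\in L^1$. No positive lower bound on $\theta_0$ is needed.

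(iii) The uniqueness proof also applies to weak solutions defined on a bounded time
interval. We do not prove uniqueness at the endpoint $s=0$, nor uniqueness of the
invariant measure.
\qed
\end{remark}

\subsection{Ideas of the proof of Theorem \ref{thm.main}}

We measure the energy at length scales below $\sqrt\tau$ by
\begin{equation}\label{1.m}
  m(\tau,Z)=\langle Z,(I-e^{\tau\Delta})Z\rangle
  =\sum_{\xi\in2\pi{\mathbb Z}^2}(1-e^{-\tau|\xi|^2})|\widehat Z(\xi)|^2,
\end{equation}
and write $m'=\pa_\tau m=\|\na e^{\tau\Delta/2}Z\|^2$. In the evolution of $m$, the
dissipation $\|\D Z\|^2$ cancels against the source term in \eqref{1.Z}. What remains
controls only local $L^1$ norms of $\D Z$. In two dimensions this is exactly enough,
since the Korn--Sobolev inequality converts these norms into local $L^2$ norms of $Z$.
We arrive at
$$
  dm\le\Big(-\frac\kappa\tau m+\Lambda m'+C\Big)dt+d\mathcal M,
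$$
where $\kappa>0$ is universal, $\Lambda$ depends on the energy and the noise, and
$\mathcal M$ is a martingale whose quadratic variation is bounded uniformly in $\tau$.
The large term $\Lambda m'$ disappears if $\tau$ decreases with speed $\Lambda$. Along
such lines, $\tau^{-\kappa/\Lambda}m$ is a supermartingale up to a bounded error.
This subcritical estimate is the main new ingredient. The use of a backward heat
kernel resembles Struwe's monotonicity formula \cite{Stw88}, although here the kernel
acts on a two-point correlation.

Once the high frequencies carry little energy, an $H^1$ estimate closes. It uses an
inequality known from the quantum drift-diffusion equation \cite{GST09,JuMa08}.

All estimates are derived for a Galerkin scheme that is reflected at the boundary of
$K$. We pass to the limit by the stochastic compactness method \cite{FlGa95}; see
\cite{DJZ19} for its use in strongly coupled systems with a quadratic entropy.
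Uniqueness is proved with the relative energy of \cite{GSW26}, in which the noise
cancels. Yudovich's argument \cite{Yud63} removes the need for a bounded gradient.
The external results that we use are stated in Appendix \ref{app}.

\section{Proof of the main results}

We fix $Z_0\in K$ and set $E_0=\|Z_0\|^2$. Constants $C$ depend only on $E_0$ and the
noise coefficients. Further dependencies are indicated by subscripts.

\subsection{Algebraic properties and functional inequalities}

\begin{lemma}[Noise operators]\label{lem.noise}
The operators $\Sigma_k$ are skew-symmetric on $H\cap H^1$, their norms as maps
$H^1\to L^2$ and $H^2\to H^1$ are square summable, and $\frac12\sum_k\Sigma_k^2=L$.
For smooth $Z\in H$ and $\tau>0$,
\begin{align}
  \sum_k\langle\Sigma_kZ,e^{\tau\Delta}Z\rangle^2&\le C\|Z\|^4,\label{2.n1}\\
  \sum_k\|\na\Sigma_k^uZ\|^2&\le\frac{F_1}2\|\Delta\psi\|^2+C\|Z\|_{H^1}^2,\label{2.n2}\\
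  2\langle LZ,-\Delta Z\rangle+\sum_k\|\na\Sigma_kZ\|^2&\le C\|Z\|_{H^1}^2.\label{2.n3}
\end{align}
\end{lemma}

\begin{proof}
The operator bounds follow from the summability of the $C^2$ norms. Skew-symmetry
follows from
\begin{equation}\label{2.skew}
  \langle\Sigma_kZ,Z'\rangle=\int\sigma_k:(\psi\na u'-\psi'\na u)dx
  +\frac12\int b_k\cdot(\psi\na\psi'-\psi'\na\psi)dx.
\end{equation}
Differentiating \eqref{1.noise} gives
\begin{equation}\label{2.fg}
  \sum_nf_n\na f_n=0,\qquad \sum_nf_n\na^2f_n=-\sum_n\na f_n\otimes\na f_n,
\end{equation}
and the same identities for $g_n$. Moreover, $\sum_i(S_i:\na u)S_i=2Du$ and
$\sum_iS_i\xi\otimes S_i\xi=|\xi|^2I+\xi\otimes\xi$. The symbol of $\Pi$ is the
projection onto the line orthogonal to $\xi$. Hence, for scalar functions $h$,
$$
  \sum_iS_i:\na\Pi\diver(hS_i)=\Delta h,\qquad
  \sum_i\|\na\Pi\diver(hS_i)\|^2=\|\Delta h\|^2.
$$
The first component of $\sum_k\Sigma_k^2Z$ is therefore
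$F_1\Pi\diver Du=2\nu_1\Delta u$, and the second one is
$$
  \frac12\sum_nf_n\Delta(f_n\psi)+\sum_{n,i}\big(g_n\pa_i+\tfrac12(\pa_ig_n)\big)^2\psi
  =\frac12(F_1\Delta\psi-F_2\psi)+G_1\Delta\psi-\frac{G_2}4\psi.
$$
This proves $\frac12\sum_k\Sigma_k^2=L$.

Let $p_\tau$ be the heat kernel on $\R^2$. For a periodic Lipschitz function $c$,
$$
  [c,e^{\tau\Delta}]\pa_jh(x)=\int_{\R^2}\big(\pa_jp_\tau(x-y)(c(x)-c(y))
  +p_\tau(x-y)\pa_jc(y)\big)h(y)dy,
$$
so $\|[c,e^{\tau\Delta}]\pa_jh\|\le C\|\na c\|_{L^\infty}\|h\|$ uniformly in $\tau$.
By \eqref{2.skew},
$$
  \langle\Sigma_kZ,e^{\tau\Delta}Z\rangle
  =\big\langle\psi,[\sigma_k,e^{\tau\Delta}]:\na u
  +\tfrac12[b_k,e^{\tau\Delta}]\cdot\na\psi\big\rangle,
$$
and \eqref{2.n1} follows. Finally,
\begin{align*}
  \sum_k\|\na\Sigma_k^uZ\|^2&=\frac12\sum_n\|\Delta(f_n\psi)\|^2,\\
  \sum_k\|\na\Sigma_k^\psi Z\|^2&=\sum_n\|\na(f_nDu)\|^2
  +\sum_{n,i}\|\na(g_n\pa_i\psi+\tfrac12\psi\pa_ig_n)\|^2.
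\end{align*}
Expand the squares. The terms quadratic in $\na^2Z$ add up to
$\frac{F_1}2\|\Delta\psi\|^2$ in the first line and to
$\frac{F_1}2\|\Delta u\|^2+G_1\|\Delta\psi\|^2$ in the second. Products of second and
first derivatives of $Z$ vanish by \eqref{2.fg}. Again by \eqref{2.fg}, the products
$\psi\,\pa_i\pa_j\psi$ have Lipschitz coefficients, so one integration by parts bounds
their integrals by $C\|\psi\|_{H^1}^2$. The remaining terms are bounded by
$C\|Z\|_{H^1}^2$. This gives \eqref{2.n2}. It also gives \eqref{2.n3}, because
$2\langle LZ,-\Delta Z\rangle\le-2\nu_1\|\Delta u\|^2-2\nu_2\|\Delta\psi\|^2$.
\end{proof}

In the next three lemmas, $Z\in K$ is smooth and $\delta,\tau>0$. We abbreviate
$$
  \rho=\psi+\delta,\qquad a=\D Z,\qquad Q_\delta(Z)=(0,|a|^2/\rho),\qquad
  \overline h=e^{\tau\Delta/2}h,
$$
as well as $m=m(\tau,Z)$ and $m'=m'(\tau,Z)$. Note that
$\langle AZ,Z'\rangle=-\langle\D Z,\D Z'\rangle$ for smooth $Z,Z'\in H$.

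\begin{lemma}[Coercivity at high frequencies]\label{lem.coer}
There is a universal constant $\kappa>0$ such that
$$
  \langle AZ+Q_\delta(Z),(I-e^{\tau\Delta})Z\rangle\le-\frac\kappa\tau m+2m'.
$$
\end{lemma}

\begin{proof}
Since $(I-e^{\tau\Delta})\psi=(I-e^{\tau\Delta})\rho$, the left-hand side equals
$$
  \big(-\|a\|^2+\|\overline a\|^2\big)
  +\Big(\|a\|^2-\int\overline{|a|^2/\rho}\ \overline\rho\,dx\Big).
$$
The Cauchy--Schwarz inequality gives
$(\overline{|a|})^2\le\overline{|a|^2/\rho}\ \overline\rho$ pointwise, and
$\|\overline a\|^2\le\|\na\overline Z\|^2=m'$. Thus
\begin{equation}\label{2.c1}
  \langle AZ+Q_\delta(Z),(I-e^{\tau\Delta})Z\rangle\le m'-\big\|\overline{|a|}\big\|^2.
\end{equation}

We regard $Z$ as a periodic function on $\R^2$. All constants in the rest of this proof
are universal. Let $\chi$ be the normalized indicator function of the disc
$B(0,\sqrt\tau)$, and fix $z\in\R^2$. Proposition \ref{prop.korn} provides an affine map
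$\ell$ such that
$$
  \|Z-\ell\|_{L^2(B(z,2\sqrt\tau))}\le C\int_{B(z,2\sqrt\tau)}|a|\,dx
  \le C\tau\,\overline{|a|}(z).
$$
The last step uses $p_{\tau/2}\ge e^{-2}/(2\pi\tau)$ on $B(0,2\sqrt\tau)$.
As $\chi*\ell=\ell$, we obtain
$$
  \|Z-\chi*Z\|_{L^2(B(z,\sqrt\tau))}\le2\|Z-\ell\|_{L^2(B(z,2\sqrt\tau))}
  \le C\tau\,\overline{|a|}(z).
$$
We square and integrate over $z\in\T^2$. The left-hand side gives
$\pi\tau\|Z-\chi*Z\|^2$, so
$$
  \|Z-\chi*Z\|^2\le C\tau\big\|\overline{|a|}\big\|^2.
$$
There is a universal $x_0$ such that $|\widehat\chi(\xi)|\le\frac12$ whenever
$\tau|\xi|^2\ge x_0$. For $0\le x\le x_0$ we have $1-e^{-x}\le e^{x_0}xe^{-x}$.
Splitting the sum in \eqref{1.m} accordingly yields
$$
  m\le4\|Z-\chi*Z\|^2+e^{x_0}\tau m'
  \le\kappa^{-1}\tau\Big(\big\|\overline{|a|}\big\|^2+m'\Big)
$$
with a universal $\kappa>0$. Together with \eqref{2.c1}, this proves the lemma.
\end{proof}

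\begin{lemma}[Energy flux]\label{lem.flux}
If $\|Z\|^2\le E_0$, then
$$
  |\langle u\cdot\na Z,(I-e^{\tau\Delta})Z\rangle|\le\frac{\kappa}{2\tau}m+Cm'.
$$
\end{lemma}

\begin{proof}
We write the flux as a commutator, as in \cite{CET94}. Since $u$ and $\overline u$ are
solenoidal,
$$
  \langle u\cdot\na Z,(I-e^{\tau\Delta})Z\rangle
  =\sum_j\int\big(\overline{u_jZ}-\overline u_j\overline Z\big)\cdot\pa_j\overline Z\,dx.
$$
At each point, $\overline{u\otimes Z}-\overline u\otimes\overline Z$ is a covariance
with respect to a probability measure. Its modulus is at most the variance
$\overline{|Z|^2}-|\overline Z|^2$, whose integral equals $m$. The flux is therefore
bounded by $m\|\na\overline Z\|_{L^\infty}$.

We have $\sum_{\xi\neq0}e^{-\tau|\xi|^2/2}\le C/\tau$ and, for every $\eps>0$ and
$x\ge0$, $xe^{-x/2}\le\eps(1-e^{-x})+C_\eps xe^{-x}$. By the Cauchy--Schwarz inequality,
$$
  \|\na\overline Z\|_{L^\infty}^2
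  \le\frac C{\tau^2}\sum_\xi\tau|\xi|^2e^{-\tau|\xi|^2/2}|\widehat Z(\xi)|^2
  \le\frac C{\tau^2}(\eps m+C_\eps\tau m').
$$
Since $m\le E_0$, it follows that
$$
  m\|\na\overline Z\|_{L^\infty}\le C\sqrt\eps\,\frac m\tau
  +C_\eps\Big(\frac m\tau\,m'\Big)^{1/2}.
$$
It remains to choose $\eps$ small and to apply Young's inequality.
\end{proof}

\begin{lemma}[Second derivatives]\label{lem.second}
It holds that $\langle AZ+Q_\delta(Z),-\Delta Z\rangle\le-\frac19\|\Delta\psi\|^2$.
\end{lemma}

\begin{proof}
Let $v=\log\rho$. Expanding the square and integrating by parts, we find
$$
  \int\rho^2|\na(a/\rho)|^2dx=\|\na a\|^2+\int\frac{|a|^2}{\rho}\Delta\rho\,dx
  =-\langle AZ+Q_\delta(Z),-\Delta Z\rangle.
$$
The left-hand side is at least $\|\rho\na^2v\|^2$, since $a/\rho=(Du/\rho,\na v)$.
The remaining step is known \cite{GST09,JuMa08}, and we include the short argument.
From
$$
  \int\rho^2|\na v|^4dx=-\frac12\int\rho^2\diver(|\na v|^2\na v)dx
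  \le2\int\rho^2|\na^2v||\na v|^2dx
$$
we get $\|\rho|\na v|^2\|\le2\|\rho\na^2v\|$. As
$\na^2\psi=\rho(\na^2v+\na v\otimes\na v)$, this yields
$\|\Delta\psi\|=\|\na^2\psi\|\le3\|\rho\na^2v\|$.
\end{proof}

\subsection{Stochastic Galerkin approximation}

Let $H_N\subset H$ consist of the trigonometric polynomials of degree at most $N$ in
each variable, and let $P_N$ be the orthogonal projection of $L^2(\T^2;\R^3)$ onto
$H_N$. The set $K_N=K\cap H_N$ is a closed convex cone with nonempty interior in $H_N$,
and $e^{\tau\Delta}K_N\subset K_N$. Let $V_N$ be the convolution with the product
Fej\'er kernel of degree $N$. It maps $K$ into $K_N$, is a contraction in every $L^p$,
and has Fourier multipliers in $[0,1]$.

On a given stochastic basis, we consider the reflected equation
\begin{equation}\label{2.gal}
\begin{aligned}
  dZ_N&=P_N\big((A+L)Z_N+Q_{1/N}(Z_N)-u_N\cdot\na Z_N\big)dt
  +\sum_kP_N\Sigma_kZ_N\,d\beta_k+dR_N,\\
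  Z_N(0)&=V_NZ_0.
\end{aligned}
\end{equation}
Here $Z_N$ is continuous and $K_N$-valued. The process $R_N$ is continuous,
$H_N$-valued, and of locally bounded variation, with $R_N(0)=0$ and
$\langle\Phi-Z_N,dR_N\rangle\ge0$ for every continuous $K_N$-valued path $\Phi$.
Because $K_N$ is a cone, this means that
\begin{equation}\label{2.R}
  \langle Z_N,dR_N\rangle=0,\qquad\langle\Phi,dR_N\rangle\ge0.
\end{equation}
Choosing $\Phi=\pm(v,0)$ shows that $R_N$ has no velocity component. Choosing
$\Phi=e^{\tau\Delta}Z_N$, where $\tau$ may depend continuously on time, gives the first
inequality in
\begin{equation}\label{2.R2}
  \langle(I-e^{\tau\Delta})Z_N,dR_N\rangle\le0,\qquad
  \langle-\Delta Z_N,dR_N\rangle\le0.
\end{equation}
The second one follows on dividing by $\tau$ and letting $\tau\to0$. We write
$q_N=|\D Z_N|^2/(\psi_N+1/N)$.

\begin{lemma}\label{lem.gal}
Problem \eqref{2.gal} has a unique global solution, adapted to the augmented filtration
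of $\beta$. It satisfies
\begin{equation}\label{2.energy}
  \frac d{dt}\|Z_N\|^2=-\frac2N\int q_Ndx-\sum_k\|(I-P_N)\Sigma_kZ_N\|^2,
\end{equation}
so that $\|Z_N(t)\|^2\le E_0$, and
\begin{equation}\label{2.mass}
  \E\int_0^T\!\!\int q_N\,dxdt\le(1+\nu_0T)\|Z_0\|.
\end{equation}
\end{lemma}

\begin{proof}
The process $\sum_k\beta_kP_N\Sigma_k$ is a Brownian motion in the finite-dimensional
space of linear maps on $H_N$. The coefficients are Lipschitz on the compact convex set
$K_N\cap\{\|Z\|^2\le E_0+1\}$. We compose them with the nearest-point projection onto
this set and apply Theorem \ref{thm.refl}. As long as $\|Z_N\|^2\le E_0+1$, It\^o's
formula gives \eqref{2.energy}. Here we use \eqref{2.R},
$\langle\Sigma_kZ,Z\rangle=0$, and $2\langle LZ,Z\rangle=-\sum_k\|\Sigma_kZ\|^2$.
Hence the modification of the coefficients is never active. Estimate \eqref{2.mass}
follows by testing \eqref{2.gal} with $(0,1)\in K_N$ and taking expectations.
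\end{proof}

Since $Z_N$ is bounded in a finite-dimensional space, all stochastic integrals in the
next subsection are true martingales.

\subsection{Uniform estimates}

\begin{lemma}[Monotonicity formula]\label{lem.mono}
There is $\Lambda\ge\max\{1,4\kappa\}$, depending only on $E_0$ and the noise, with the
following property. Let $\tau_0>0$, $\tau_t=\tau_0-\Lambda t$, and
$m_t=m(\tau_t,Z_N(t))$. Then, for $t<\tau_0/\Lambda$,
\begin{equation}\label{2.mono}
  dm_t\le\Big(-\frac{\kappa}{\tau_t}m_t+C\Big)dt+\sum_kh_k\,d\beta_k,
  \qquad\sum_kh_k^2\le C,
\end{equation}
where $h_k=-2\langle\Sigma_kZ_N,e^{\tau_t\Delta}Z_N\rangle$.
\end{lemma}

\begin{proof}
We omit the index $N$ on $Z_N$ and put $J=e^{\tau_t\Delta}$. It\^o's formula,
skew-symmetry, and \eqref{2.R2} give
\begin{align*}
  dm_t&\le-\Lambda m'dt+2\langle AZ+Q_{1/N}(Z)-u\cdot\na Z,(I-J)Z\rangle dt
  +\sum_kh_kd\beta_k\\
  &\quad+\Big(2\langle LZ,(I-J)Z\rangle
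  +\sum_k\langle P_N\Sigma_kZ,(I-J)P_N\Sigma_kZ\rangle\Big)dt.
\end{align*}
As $0\le I-J\le I$, the last sum is at most
$\sum_k\|\Sigma_kZ\|^2=-2\langle LZ,Z\rangle$. The bracket in the second line is thus
at most $-2\langle LZ,JZ\rangle\le2\nu_2m'+2\nu_0E_0$. By Lemmas \ref{lem.coer} and
\ref{lem.flux}, the second term in the first line is at most
$(-\kappa m_t/\tau_t+Cm')dt$. For $\Lambda$ large, the terms containing $m'$ have a
nonpositive sum. The bound for $h_k$ is \eqref{2.n1}.
\end{proof}

From now on, $\gamma=\kappa/\Lambda\in(0,\frac14]$.

\begin{lemma}[No concentration of energy]\label{lem.conc}
For all $N$, $t>0$, $T>0$, $t_0\ge1$, and $0<\tau\le1$,
\begin{align}
  \E\,m(t,Z_N(t))&\le m((1+\Lambda)t,Z_0)+Ct,\label{2.m1}\\
  \E\sup_{0\le t\le T}m(\tau,Z_N(t))&\le2m(\sqrt\tau,Z_0)+C_T\tau^{\gamma/2},\label{2.m2}\\
  \E\sup_{t_0\le t\le t_0+1}m(\tau,Z_N(t))&\le C\tau^{\gamma/2}.\label{2.m3}
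\end{align}
\end{lemma}

\begin{proof}
We have $m(\cdot,V_NZ_0)\le m(\cdot,Z_0)$. Hence \eqref{2.m1} follows from
\eqref{2.mono} with $\tau_0=(1+\Lambda)t$.

Since $d\tau_t^{-\gamma}=\kappa\tau_t^{-\gamma-1}dt$, inequality \eqref{2.mono} implies
$$
  d(\tau_t^{-\gamma}m_t)\le C\tau_t^{-\gamma}dt+\sum_k\tau_t^{-\gamma}h_kd\beta_k.
$$
Let $T'=\min\{T,\tau_0/\Lambda\}$. Then $\tau_t\ge T'-t$, so the integrals of
$\tau_t^{-\gamma}$ and $\tau_t^{-2\gamma}$ over $(0,T')$ are bounded by $C_T$, uniformly
in $\tau_0$. Consequently,
\begin{equation}\label{2.char}
  m(\tau_t,Z_N(t))\le\tau_t^\gamma\big(\tau_0^{-\gamma}m(\tau_0,Z_0)+C_T+S(\tau_0)\big)
\end{equation}
for $t\le T$ with $\tau_t>0$. Here $S(\tau_0)$ is the supremum on $[0,T']$ of the modulus
of a martingale whose quadratic variation is at most $C_T$. The
Burkholder--Davis--Gundy inequality gives $\E S(\tau_0)^{2/\gamma}\le C_T$. Bounding a
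maximum by a sum, we see that
$$
  S^*=\max\{S(j\tau):\ j\in\N,\ 1\le j\le2+\Lambda T/\tau\}
  \quad\mbox{satisfies}\quad\E S^*\le C_T\tau^{-\gamma/2}.
$$

Given $t\in[0,T]$, choose $j$ in this range such that $\tau_0=j\tau$ satisfies
$\tau\le\tau_0-\Lambda t<2\tau$. As $m$ is nondecreasing in its first argument,
\eqref{2.char} yields
$$
  m(\tau,Z_N(t))\le2(\tau/\tau_0)^\gamma m(\tau_0,Z_0)+2\tau^\gamma(C_T+S^*).
$$
The first term on the right is at most $2m(\sqrt\tau,Z_0)$ if $\tau_0\le\sqrt\tau$, and
at most $2E_0\tau^{\gamma/2}$ otherwise. This proves \eqref{2.m2}.

For $t\ge1$ only the second alternative occurs, and the initial value enters only
through the bound $E_0$. The same argument with $T=2$, started at time $t_0-1$,
therefore gives \eqref{2.m3}.
\end{proof}

\begin{lemma}[Higher regularity]\label{lem.reg}
Let $\alpha=2$, or let $\alpha=1-s$ and $Z_0\in H^s$ with $0<s\le1$. Then, for every
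$T>0$, the random variables $X_{\alpha,T}(Z_N)$, $N\in\N$, are bounded in probability.
Moreover, the family $\{\|\na Z_N(t)\|:N\in\N,\ t\ge2\}$ is bounded in probability.
\end{lemma}

\begin{proof}
We omit the index $N$ and denote by $\mathcal M$ various martingales starting at zero.
On $\T^2$ we have $\langle u\cdot\na u,\Delta u\rangle=0$, and an integration by parts
gives $|\langle u\cdot\na\psi,\Delta\psi\rangle|\le\|\na Z\|_{L^3}^3$. By It\^o's formula,
Lemma \ref{lem.second}, \eqref{2.n3}, and \eqref{2.R2},
$$
  d\|\na Z\|^2+\tfrac29\|\Delta\psi\|^2dt
  \le\big(2\|\na Z\|_{L^3}^3+C\|Z\|_{H^1}^2\big)dt+d\mathcal M.
$$
The velocity equation and \eqref{2.n2} give
$$
  d\|\na u\|^2+\|\Delta u\|^2dt
  \le\Big(\frac{F_1}2\|\Delta\psi\|^2+C\|Z\|_{H^1}^2\Big)dt+d\mathcal M.
$$
With $\eta=1/(9+9F_1)$ and $Y=\|\na Z\|^2+\eta\|\na u\|^2$, we infer that
\begin{equation}\label{2.Y}
  dY+\eta\|\Delta Z\|^2dt\le\big(2\|\na Z\|_{L^3}^3+C\|Z\|_{H^1}^2\big)dt+d\mathcal M.
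\end{equation}

Apply the Gagliardo--Nirenberg inequality $\|\na h\|_{L^3}^3\le C\|h\|\|\Delta h\|^2$ to
$h=(I-e^{\tau\Delta})Z$, which satisfies $\|h\|^2\le m(\tau,Z)$. The function
$e^{\tau\Delta}Z$ is controlled by the energy. Thus
$$
  2\|\na Z\|_{L^3}^3+C\|Z\|_{H^1}^2
  \le\Big(C_1m(\tau,Z)^{1/2}+\frac\eta4\Big)\|\Delta Z\|^2+C_\tau
$$
with a universal $C_1$. Let $\zeta$ be the first time at which
$C_1m(\tau,Z(t))^{1/2}\ge\eta/4$. By \eqref{2.m2}, $\Prob(\zeta\le T)\to0$ as $\tau\to0$,
uniformly in $N$. On $[0,\zeta]$, inequality \eqref{2.Y} becomes
$$
  dY+\frac\eta2\|\Delta Z\|^2dt\le C_\tau dt+d\mathcal M.
$$

We multiply by $t^\alpha$. The elementary bound $4x\le\frac\eta4x^2+C(1-e^{-x})$, used
with $x=t|\xi|^2$, shows that
$$
  \alpha t^{\alpha-1}Y\le4t^{\alpha-1}\|\na Z\|^2
  \le\frac\eta4t^\alpha\|\Delta Z\|^2+Ct^{\alpha-2}m(t,Z(t)).
$$
Set $\Xi(t)=t^\alpha Y(t)+\frac\eta4\int_0^tr^\alpha\|\Delta Z\|^2dr$. If $\alpha>0$,
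every stopping time $\zeta'\le\min\{\zeta,T\}$ satisfies
$$
  \E\,\Xi(\zeta')\le C_{\tau,T}+C\int_0^Tt^{\alpha-2}\,\E\,m(t,Z(t))dt.
$$
For $\alpha=2$, the integral is at most $E_0T$. For $\alpha=1-s\in(0,1)$, it is bounded
uniformly in $N$ by \eqref{2.m1}, because
$$
  \int_0^\infty t^{-1-s}m(t,Z_0)dt=c_s\|(-\Delta)^{s/2}Z_0\|^2.
$$
For $\alpha=0$, the integral is replaced by $Y(0)\le2\|\na Z_0\|^2$. In all cases,
$\E\,\Xi(\zeta')\le C'$ with $C'$ independent of $N$ and $\zeta'$. Stopping when $\Xi$
reaches a level $\lambda$, we obtain
$$
  \Prob\Big(\sup_{t\le T}\Xi(t)\ge\lambda\Big)\le\Prob(\zeta\le T)+C'/\lambda.
$$
Choosing first $\tau$ small and then $\lambda$ large proves the first assertion.

For the second one, repeat the argument on $[t_0,t_0+1]$, $t_0\ge1$, with the weight
$(t-t_0)^2$ and with \eqref{2.m3} in place of \eqref{2.m2}. No constant depends on $t_0$.
\end{proof}

\subsection{Tightness}

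\begin{lemma}\label{lem.tight}
The laws of $Z_N$ are tight on $C([0,\infty);H)$.
\end{lemma}

\begin{proof}
Fix $T>0$. For $\|Z\|^2\le E_0$, we have
$$
  \|Z-V_MZ\|\le m(\tau,Z)^{1/2}+E_0^{1/2}\|(I-V_M)e^{\tau\Delta}\|_{L^2\to L^2}.
$$
By \eqref{2.m2}, it follows that
\begin{equation}\label{2.tail}
  \sup_{t\le T}\|Z_N(t)-V_MZ_N(t)\|\to0\quad\mbox{in probability as }M\to\infty,
  \mbox{ uniformly in }N.
\end{equation}

Let $r<t\le T$ and $\Phi=V_MZ_N(r)\in K_N$. Since $\|Z_N(t)\|\le\|Z_N(r)\|$,
\begin{align*}
  \|Z_N(t)-Z_N(r)\|^2&\le2\langle Z_N(r)-Z_N(t),Z_N(r)\rangle\\
  &\le2\langle Z_N(r)-Z_N(t),\Phi\rangle+C\|Z_N(r)-V_MZ_N(r)\|.
\end{align*}
When \eqref{2.gal} is tested with $\Phi$, the contributions of $Q_{1/N}$ and $R_N$ are
nonnegative. Therefore
$$
  \langle Z_N(r)-Z_N(t),\Phi\rangle\le C_M(t-r)+C\|I(t)-I(r)\|,\qquad
  I(t)=\sum_k\int_0^tP_MP_N\Sigma_kZ_Nd\beta_k.
$$
Skew-symmetry gives $\sum_k\|P_MP_N\Sigma_kZ_N\|^2\le C_M$. By Kolmogorov's criterion,
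the norm of $I$ in $C^{1/4}([0,T];H)$ is bounded in probability for fixed $M$, uniformly
in $N$. Taking first $M$ large and then $t-r$ small, we see that the modulus of
continuity of $Z_N$ tends to zero in probability, uniformly in $N$. Together with
\eqref{2.tail} and the energy bound, this is the Arzel\`a--Ascoli criterion for tightness.
\end{proof}

\subsection{Convergence of the approximate solutions}\label{sec.conv}

By the theorems of Prokhorov and Skorokhod, we may pass to a subsequence and to a new
probability space on which copies $(Z_N,\beta^N)$ of $(Z_N,\beta)$ converge almost
surely to a limit $(Z,\beta)$ in $C([0,\infty);H)\times C([0,\infty);\R)^{\N}$.
Independence of the future increments of $\beta^N$ from the past of $(Z_N,\beta^N)$ is
preserved in the limit. Hence the $\beta_k$ are independent Brownian motions for the
usual augmentation of the filtration generated by $(Z,\beta)$.

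\begin{lemma}\label{lem.limit}
The process $Z$ is a weak solution with properties {\rm (i)} and {\rm (ii)} of Theorem
\ref{thm.main}.
\end{lemma}

\begin{proof}
Clearly $Z(t)\in K$ and $Z(0)=Z_0$. The functional $X_{\alpha,T}$ is lower
semicontinuous on $C([0,T];H)$. By Lemma \ref{lem.reg} and Fatou's lemma, along any
deterministic subsequence,
\begin{equation}\label{2.liminf}
  X_{\alpha,T}(Z)\le\liminf_{N\to\infty}X_{\alpha,T}(Z_N)<\infty\quad\mbox{a.s.}
\end{equation}
This proves (ii). For $0<t_0<t_1$, identity \eqref{2.energy} gives
$$
  0\le\|Z_N(t_0)\|^2-\|Z_N(t_1)\|^2
  \le\frac2N\int_0^{t_1}\!\!\int q_Ndxdt+\frac C{N^2}\int_{t_0}^{t_1}\|Z_N\|_{H^2}^2dt.
$$
The right-hand side tends to zero in probability by \eqref{2.mass} and Lemma
\ref{lem.reg}. Thus $\|Z\|$ is constant on $(0,\infty)$, and (i) follows by continuity.

Let $\Phi=(v,\varphi)\in H_M$ with $\varphi\ge0$, and let $N\ge M$. We form
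$\mathcal R_\Phi[Z_N]$ with the datum $V_NZ_0$ and the noise $\beta^N$. By \eqref{2.gal}
and \eqref{2.R},
\begin{equation}\label{2.incr}
  \mathcal R_\Phi[Z_N](t_1)-\mathcal R_\Phi[Z_N](t_0)
  \ge\int_{t_0}^{t_1}\!\!\int\varphi\,q_N\,dxdt,\qquad 0\le t_0<t_1.
\end{equation}
This property depends only on the joint law, so it holds on the new probability space.
The deterministic integrals in $\mathcal R_\Phi$ are continuous on $C([0,T];H)$, and the
stochastic integrals converge by Lemma \ref{lem.int}. Hence, along a subsequence,
$\mathcal R_\Phi[Z_N](t)\to\mathcal R_\Phi[Z](t)$ for a.e.\ $t$, almost surely.

By \eqref{2.liminf} and interpolation, almost every sample point admits a further
subsequence along which $Z_N\to Z$ in $L^2_{\rm loc}((0,T];H^1)$ and
$(\psi_N,\D Z_N)\to(\psi,\D Z)$ a.e. The function $(\psi,a)\mapsto|a|^2/\psi$ is lower
semicontinuous on $\{\psi\ge0\}$. Fatou's lemma in \eqref{2.incr} and the continuity of
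$\mathcal R_\Phi[Z]$ now give
\begin{equation}\label{2.incr2}
  \mathcal R_\Phi[Z](t_1)-\mathcal R_\Phi[Z](t_0)
  \ge\int_{t_0}^{t_1}\!\!\int\varphi\frac{|\D Z|^2}{\psi}dxdt
  \qquad\mbox{for all }0\le t_0<t_1.
\end{equation}
By density of a countable subset in each $K_M$, this holds almost surely for all such
$\Phi$ at once.

Taking $\Phi=\pm(v,0)$ shows that $\mathcal R_{(v,0)}[Z]=0$. Furthermore,
$\varphi\mapsto\mathcal R_{(0,\varphi)}[Z](t)$ is a positive linear functional on the
trigonometric polynomials. It is therefore given by a finite measure on $\T^2$, which is
adapted, nondecreasing, and continuous in $t$. These measures define the measure $q$ of
Definition \ref{def.weak}, and \eqref{2.incr2} says that $q\ge(|\D Z|^2/\psi)dxdt$.
\end{proof}

\subsection{The temperature equation}\label{sec.temp}

We show that every weak solution satisfying (i) and (ii) also satisfies (iii). This
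completes the proof of Theorem \ref{thm.main}(a).

Fix $0<t_0<t_1$ and $\varphi\in C^\infty(\T^2)$. By (ii), the function
$h=(1+\nu_2)\Delta\psi-\nu_0\psi-u\cdot\na\psi$ belongs to $L^2((t_0,t_1)\times\T^2)$,
and $\sum_k\|\Sigma_kZ\|^2$ is bounded on $[t_0,t_1]$. Apply the finite-dimensional It\^o
formula to $\frac12\int\varphi(V_M\psi)^2dx$. As $M\to\infty$, all terms other than
$$
  \Gamma_M(\varphi)=\int_{(t_0,t_1]\times\T^2}V_M(\varphi V_M\psi)\,dq
$$
converge in probability. So $\Gamma_M(\varphi)$ converges as well, to a limit
$\Gamma(\varphi)$ that is linear in $\varphi$, and
\begin{equation}\label{2.temp}
\begin{aligned}
  \int\varphi\big(\theta(t_1)-\theta(t_0)\big)dx
  &=\Gamma(\varphi)+\int_{t_0}^{t_1}\!\!\int\varphi
  \Big(\psi h+\frac12\sum_k|\Sigma_k^\psi Z|^2\Big)dxdt\\
  &\quad+\sum_k\int_{t_0}^{t_1}\langle\varphi\psi,\Sigma_k^\psi Z\rangle d\beta_k.
\end{aligned}
\end{equation}

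Since $q$ is locally finite, $\D Z=0$ a.e.\ on $\{\psi=0\}$. For $\varphi\ge0$, the
positivity of $V_M$ and Fatou's lemma therefore give
\begin{equation}\label{2.Gamma}
  \Gamma(\varphi)\ge\int_{t_0}^{t_1}\!\!\int\varphi|\D Z|^2dxdt.
\end{equation}
Now add \eqref{2.temp} with $\varphi=1$ to It\^o's formula for $\frac12\|u\|^2$. The
noise terms cancel by Lemma \ref{lem.noise}, and we obtain
$$
  0=\frac12\|Z(t_1)\|^2-\frac12\|Z(t_0)\|^2=\Gamma(1)-\int_{t_0}^{t_1}\|\D Z\|^2dt.
$$
Applying \eqref{2.Gamma} to $\|\varphi\|_{L^\infty}\pm\varphi$ shows that
\eqref{2.Gamma} is an equality for every $\varphi$. We insert this and the identity
$$
  \sum_k|\Sigma_k^\psi Z|^2=F_1|Du|^2+G_1|\na\psi|^2+\frac{G_2}4\psi^2
$$
into \eqref{2.temp}. Using $\psi\Delta\psi=\Delta\theta-|\na\psi|^2$ and
$|\na\psi|^2=2|\na\sqrt\theta|^2$, we arrive at \eqref{1.theta}. By continuity, the
exceptional set can be chosen independently of $t_0$, $t_1$, and $\varphi$.

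\subsection{Uniqueness and continuous dependence}\label{sec.uniq}

Let $Z$ be any weak solution. H\"older's inequality gives
$\|\D Z\|_{L^{4/3}}^2\le\|\psi\|\int|\D Z|^2/\psi\,dx$, and the test function $(0,1)$
gives $\E\,q([0,T]\times\T^2)\le(1+\nu_0T)\|Z_0\|$. By Korn's inequality in $L^{4/3}$ and
the embedding $W^{1,4/3}(\T^2)\hookrightarrow L^4(\T^2)$,
\begin{equation}\label{2.L4}
  \E\int_0^T\|Z\|_{L^4}^2dt\le C_T\|Z_0\|^2.
\end{equation}

\begin{proposition}\label{prop.stab}
Let $Z$ and $Z'$ be weak solutions on the same stochastic basis, with data $Z_0$ and
$Z_0'$. Assume that $Z'(0)=Z_0'$ and $Z'\in C([0,T];H)\cap L^p(0,T;H^2)$ almost surely,
for some $p>1$. Set $U=Z-Z'$. Then, almost surely, whenever $t<T$ and
$\|Z_0-Z_0'\|^2<\eps<\|U(t)\|^2$,
\begin{equation}\label{2.osgood}
  \int_\eps^{\|U(t)\|^2}\frac{dy}{y\sqrt{\log(e+1/y)}}
  \le C\int_0^T\|Z'\|_{H^2}\sqrt{\log(e^2+\|U\|_{L^4}^2)}\,dr<\infty.
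\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: relative energy.} The Fourier coefficients of $Z$ are right-continuous
semimartingales, with $Z(0-)=Z_0$, and those of $Z'$ are continuous semimartingales.
Writing $V=V_M$, the product rule gives
\begin{align*}
  \langle Z(t),VZ'(t)\rangle-\langle Z_0,VZ_0'\rangle
  &=2\int_0^t\langle Z,AVZ'\rangle dr
  +\int_{[0,t]\times\T^2}\big(V\psi'\,dq+V\psi\,dq'\big)\\
  &\quad+\int_0^t\Big\langle Z,2LVZ'-\sum_k\Sigma_kV\Sigma_kZ'\Big\rangle dr\\
  &\quad+\sum_k\int_0^t\langle Z,(V\Sigma_k-\Sigma_kV)Z'\rangle d\beta_k\\
  &\quad+\int_0^t\big(\langle Z,u\cdot\na VZ'\rangle
  -\langle VZ,u'\cdot\na Z'\rangle\big)dr.
\end{align*}
No left limits are needed, because $q'$ has no atoms in time.

Let $M\to\infty$. The second line tends to zero by Lemma \ref{lem.noise}, since $Z$ is
bounded in $H$ and $Z'\in L^1(0,T;H^2)$. The third line tends to zero in probability,
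since $Z'\in L^2(0,T;H^1)$ by interpolation.

In the first line, the first integral tends to
$-2\int_0^t\langle\D Z,\D Z'\rangle dr$. By Fatou's lemma, the lower limit of the second
integral is at least
$$
  \int_0^t\!\!\int\Big(\psi'\frac{|\D Z|^2}\psi+\psi\frac{|\D Z'|^2}{\psi'}\Big)dxdr
  \ge2\int_0^t\!\!\int|\D Z||\D Z'|\,dxdr.
$$
The pointwise inequality used here also holds a.e.\ on $\{\psi\psi'=0\}$, where its
right-hand side vanishes. Thus the first line has a nonnegative lower limit.

For the last line we use that, for $\lambda\ge2$,
\begin{equation}\label{2.interp}
  \|h\|_{L^\lambda}\le C\sqrt\lambda\,\|h\|_{H^1},\qquad
  \|h\|_{L^{2\lambda/(\lambda-1)}}\le\|h\|^{1-2/\lambda}\|h\|_{L^4}^{2/\lambda}.
\end{equation}
The integrand is therefore dominated by a multiple of
$\|Z'\|_{H^2}(\|Z\|_{L^4}+\|Z'\|_{L^4})^{4/\lambda}$. By \eqref{2.L4}, this is integrable
for $\lambda\ge2p/(p-1)$. For a.e.\ time, the integrand converges to
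$\langle Z,(u-u')\cdot\na Z'\rangle=\langle U,(u-u')\cdot\na Z'\rangle$.

Combining these limits with the energy inequalities for $Z$ and $Z'$, we find
\begin{equation}\label{2.rel}
  \|U(t)\|^2\le\|Z_0-Z_0'\|^2+2\int_0^t\!\!\int|U|^2|\na Z'|\,dxdr.
\end{equation}
This holds almost surely for all rational $t$, and then for all $t<T$ by weak
right-continuity.

\emph{Step 2: Yudovich's argument.} Let
$y(t)=\eps+2\int_0^t\!\int|U|^2|\na Z'|dxdr$, so that $\|U\|^2\le y$ by \eqref{2.rel}.
By \eqref{2.interp}, for a.e.\ $t$ and all $\lambda\ge2$,
$$
  \frac{dy}{dt}\le C\sqrt\lambda\,\|Z'\|_{H^2}\,y\,\big(\|U\|_{L^4}^2/y\big)^{2/\lambda}.
$$
Choose $\lambda=\log(e^2+\|U\|_{L^4}^2/y)$. Then the last factor is at most $e^2$, and
$$
  \lambda\le2\log(e^2+\|U\|_{L^4}^2)\log(e+1/y).
$$
Separation of variables gives \eqref{2.osgood}. Its right-hand side is finite by
H\"older's inequality and \eqref{2.L4}.
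\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}(b)]
We may assume that $s\le1$. By H\"older's inequality, \eqref{1.X} with $\alpha=1-s$
implies $Z\in L^p(0,T;H^2)$ for $1<p<2/(2-s)$. The left-hand side of \eqref{2.osgood}
diverges as $\eps\to0$. Hence a weak solution with properties (i) and (ii) coincides
with every other weak solution that has the same basis and the same datum.

Take any two subsequences $(Z_{N_j})$ and $(Z_{N_j'})$ of the Galerkin approximations on
the given basis. Apply the argument of section \ref{sec.conv} to the triples
$(Z_{N_j},Z_{N_j'},\beta)$. Along a further subsequence, the limit consists of two weak
solutions with properties (i) and (ii) on a common basis, and these coincide. By Lemma
\ref{lem.GK}, $Z_N$ converges in probability in $C([0,\infty);H)$ on the given basis.
The limit $Z$ is adapted to the augmented filtration of $\beta$. The proofs of Lemma
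\ref{lem.limit} and section \ref{sec.temp} show that it is a weak solution satisfying
(i)--(iii). It is therefore the only weak solution.

Finally, apply Proposition \ref{prop.stab} to the pair $(Z^j,Z)$. By \eqref{2.L4}, the
right-hand side of \eqref{2.osgood} is bounded in probability uniformly in $j$, whereas
$\eps$ may be sent to zero as $j\to\infty$. This gives the continuous dependence.
\end{proof}

\subsection{Invariant measures}

\begin{proof}[Proof of Corollary \ref{coro.inv}]
The test functions $(e_i,0)$ show that $\int u\,dx$ is conserved. Together with (i) and
(ii), this implies that solutions starting in $\mathcal X$ remain in $\mathcal X$. The
Feller property follows from the continuous dependence in Theorem \ref{thm.main}(b).

Proposition \ref{prop.stab} holds with the same proof for bounded random initial data
that are measurable at the initial time. Fix $t_0>0$ and approximate $Z(t_0)$ uniformly
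in $H$ by measurable functions of $Z(t_0)$ with countably many values in $\mathcal X$.
For each such value, the solution restarted at time $t_0$ is a function of the
increments of $\beta$ after $t_0$, and is thus independent of the past. The restarted
solutions converge in probability to $Z(t_0+\cdot)$. With the Feller property, this
proves the Markov property.

Fix a datum in $\mathcal X$. By Lemma \ref{lem.reg} and lower semicontinuity, the family
$\{\|\na Z(t)\|:t\ge0\}$ is bounded in probability. The sets
$\{Z\in\mathcal X:\|\na Z\|\le\lambda\}$ are compact in the metric of $H$. The averages
$T^{-1}\int_0^T\operatorname{Law}(Z(t))dt$ are therefore tight on $\mathcal X$. By the
Krylov--Bogoliubov argument, each of their limit points as $T\to\infty$ is invariant.
\end{proof}

\begin{appendix}
\section{Some results from analysis and probability}\label{app}

\subsection{The Korn--Sobolev inequality}

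The scalar inequality below is the Sobolev--Poincar\'e inequality. The vector-valued
one goes back to Strauss \cite{Str73}; see \cite[Chapter II, \S1]{Tem85}. In two
dimensions both are invariant under dilations.

\begin{proposition}\label{prop.korn}
There is a universal constant $C$ with the following property. For every disc
$\mathcal O\subset\R^2$ and all $u\in C^1(\overline{\mathcal O};\R^2)$ and
$\psi\in C^1(\overline{\mathcal O})$, there are an affine vector field $\ell$ with
$D\ell=0$ and a number $c$ such that
$$
  \|u-\ell\|_{L^2(\mathcal O)}\le C\|Du\|_{L^1(\mathcal O)},\qquad
  \|\psi-c\|_{L^2(\mathcal O)}\le C\|\na\psi\|_{L^1(\mathcal O)}.
$$
\end{proposition}

\subsection{Reflected stochastic differential equations}

The following theorem is a special case of the results in \cite{Cep98}; see also
\cite{Tan79}.

\begin{theorem}\label{thm.refl}
Let $\mathcal K\subset\R^d$ be closed and convex with nonempty interior, let
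$x_0\in\mathcal K$, let $b$ and $\sigma$ be Lipschitz continuous, and let $w$ be a
finite-dimensional Brownian motion. There is a unique pair $(X,R)$ of continuous
processes, adapted to the augmented filtration of $w$, such that $X$ is
$\mathcal K$-valued, $R$ has locally bounded variation,
$$
  dX=b(X)dt+\sigma(X)dw+dR,\qquad X(0)=x_0,\quad R(0)=0,
$$
and $(\Phi-X)\cdot dR$ is a nonnegative measure for every continuous
$\mathcal K$-valued path $\Phi$.
\end{theorem}

\subsection{Convergence results}

\begin{lemma}[Lemma 2.1 in \cite{DGT11}]\label{lem.int}
Let $\beta^N$ and $\beta$ be sequences of independent Brownian motions on one
probability space, each relative to its own filtration. Let $h^N$ and $h$ be
$\ell^2$-valued processes that are predictable for the respective filtrations. Suppose
that, in probability, $\beta_k^N\to\beta_k$ in $C([0,T])$ for every $k$ and $h^N\to h$
in $L^2(0,T;\ell^2)$. Then
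$\sum_k\int_0^\cdot h_k^Nd\beta_k^N\to\sum_k\int_0^\cdot h_kd\beta_k$ in $L^2(0,T)$ in
probability.
\end{lemma}

\begin{lemma}[Lemma 1.1 in \cite{GyKr96}]\label{lem.GK}
A sequence of random elements of a Polish space converges in probability if and only
if, for any two subsequences, the joint laws have a subsequence that converges weakly
to a measure supported on the diagonal.
\end{lemma}

\end{appendix}

\end{document}
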